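\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\D{\partial}
\def\dt{\partial_t}
\def\ep{\epsilon}
\def\lb{\lambda}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\Sod{\mathcal{S}_{\mathrm{od}}}
\def\Sev{\mathcal{S}_{\mathrm{ev}}}
\def\oS{\overline{\Sigma}}
\def\dvol{\,\mathrm{dvol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ngt}{neg}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A Sharp Criterion for Growing Modes of\\ Stationary Axisymmetric Black Holes}
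\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider axisymmetric perturbations of a stationary vacuum black hole with a non-degenerate horizon, in any dimension $D\ge4$.
We prove that the number of exponentially growing modes that are smooth at the future horizon, counted modulo gauge, equals the Morse index of the canonical energy of Hollands and Wald.
All their exponents are real.
In particular, admissible initial data of negative energy always imply a growing mode.
Together with results of Durkee--Reall and Hollands--Ishibashi, this gives growing modes for near-extremal Myers--Perry black holes with equal spins in every odd dimension $D\ge7$.
\end{abstract}

\tableofcontents

\section{Introduction}

Whether a stationary black hole survives a small disturbance is a basic question of general relativity.
In four dimensions the Kerr black holes have no exponentially growing modes \cite{Wh}.
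In higher dimensions there are many more solutions (e.g., \cite{MP}, \cite{ER}), and numerical work indicates that a number of them do have such modes (\cite{DFMRS}, \cite{DFMS}, \cite{DMS}, \cite{San}).
The perturbation equations rarely reduce to ordinary differential equations, so one wants a criterion that can be tested on initial data.

A perturbation $\gamma$ of a Ricci-flat metric $g$ obeys the linearized Einstein equation
\begin{equation}\label{LE}
\cP\gamma_{ab}-2\nabla_{(a}\nabla^c\bar\gamma_{b)c}=0,\qquad
\cP\gamma_{ab}=\Box\gamma_{ab}+2R_{acbd}\gamma^{cd},
\end{equation}
where $\bar\gamma=\gamma-\frac12(\tr\gamma)g$.
Every Lie derivative $L_\xi g$ solves \eqref{LE} and is called \emph{pure gauge}.
In the harmonic gauge $\nabla^c\bar\gamma_{bc}=0$ the equation becomes $\cP\gamma=0$.
On a stationary background \eqref{LE} has a conserved quadratic form $\cE$, the canonical energy.
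\emph{Our purpose is to show that, for axisymmetric perturbations, the Morse index of $\cE$ counts the growing modes exactly.}

The canonical energy was introduced as a stability criterion by Hollands and Wald \cite{HW}.
They argued that positivity of $\cE$ excludes growing modes, and showed that a perturbation with $\cE<0$ cannot settle down to a stationary one.
They also showed that positivity is equivalent to the local Penrose inequality of Figueras, Murata and Reall \cite{FMR}, who had asked whether a violation of that inequality implies exponential growth.

The closest work to ours is that of Prabhu and Wald \cite{PW}.
They split $\cE$ into kinetic and potential parts and proved that the kinetic part is positive.
They deduced exponential growth whenever a perturbation \emph{that is itself the time derivative of a perturbation} has negative energy.
This leaves three questions.
Can the restriction to time derivatives, which in particular constrains the data at the bifurcation surface, be removed?
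Does the growth come from a mode that is smooth at the future horizon?
How many modes are there?
For the five-dimensional black string, Collingbourne \cite{Col} constructed a mode from an explicit ordinary differential equation, and asked whether such a result could be obtained from the canonical energy.
We answer the three questions for asymptotically flat black holes.

The form of our main theorem follows, and our approach resembles, the analysis of the Vlasov--Maxwell system in a solid torus by Nguyen and Strauss \cite{NS}, which builds on \cite{Lin} and \cite{LS}.
There a reflection of the velocities splits the linearized system and forces growing modes to be purely growing.
The non-dynamical potential is eliminated by an elliptic equation, and this leaves one self-adjoint operator whose sign decides stability.
A mode is then found by following a family of operators, indexed by the exponent $\lb$, down from $\lb=\infty$.
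Our proof has analogous steps.
The reflection reverses time and the rotation angles, and the elliptic equation fixes the time slicing.
One difference is that regularity at the horizon destroys the self-adjointness of our family $\cP^\lb$.
We therefore continue its inverse in $\lb$ and compare it with the resolvent of the self-adjoint operator.
An abstract index formula of a similar kind, for separable Hamiltonian systems, is due to Lin and Zeng \cite{LZ}.

\subsection{Axial symmetry}\label{ss-sym}

Let $d=D-1\ge3$.
Let $\oS$ be a connected $d$-manifold with compact nonempty boundary $B$ and interior $\Sigma$.
Outside a compact set it is the exterior of a ball in $\RR^d$, with coordinates $y$ and $r=|y|$.
A torus $\TT$ of dimension $m\ge0$, with generators $\Phi_I$, and an involution $\varrho$ act on $\oS$, by orthogonal maps for large $r$.

We assume that the action is locally standard.
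That is, up to an automorphism of $\TT$, a neighborhood of each orbit is an invariant open subset of $\mathbb{C}^j\times(S^1)^{m-j}\times\RR^l$, with a half-space as the last factor at $B$.
The torus rotates the first two factors and $\varrho$ conjugates them.
We also assume that the orbit space $Q=\Sigma/\TT$ is simply connected.

\emph{All functions, tensors and domains in this paper are invariant under $\TT$.}
A tensor on $\Sigma$ is \emph{polar} if it is even under $\varrho$, and \emph{axial} if it is odd.
Repeated indices $I,J$ are summed, and $a\odot b=\frac12(a\otimes b+b\otimes a)$.

\subsection{Stationary black holes}\label{ss-bh}

The exterior of the black hole is $M=\RR\times\Sigma$, with a Ricci-flat metric
\begin{equation}\label{metric}
g=-N^2dt^2+h_{ij}(dy^i+\beta^idt)(dy^j+\beta^jdt),\qquad \beta=\beta^I\Phi_I .
\end{equation}
Here $h$ is a polar Riemannian metric, $N>0$ in $\Sigma$, and $h,N,\beta^I$ are smooth on $\oS$ and independent of $t$.
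For large $r$ we assume $\D^\alpha(g-g_{\mathrm{Mink}})=O(r^{-\ep_0-|\alpha|})$ for all $\alpha$ and some $\ep_0>0$.
The reflection $\iota(t,y)=(-t,\varrho y)$ is an isometry.

Each component of $B$ is assumed to be the bifurcation surface of a Killing horizon.
Precisely, $\beta^I=-\Omega^I$ is constant on it, and there are $\kappa>0$ and a collar with normal coordinate $\rho\ge0$ such that $g$ extends as a smooth Lorentzian metric across $UV=0$ in the coordinates
$$U=\rho e^{-\kappa t},\qquad V=\rho e^{\kappa t},\qquad \theta\in B .$$
The coordinate $\theta$ is taken constant along $K=\dt+\Omega^I\Phi_I$, so that $K=\kappa(V\D_V-U\D_U)$.
The future horizon is $H^+=\{U=0,\ V>0\}$.
It follows that $N/\rho$ is smooth and positive and that $B$ is totally geodesic in spacetime.
These assumptions hold for the non-extremal Kerr and Myers--Perry black holes and for the black rings of \cite{ER}.

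The second fundamental form of $\Sigma$ is $k=-N^{-1}d\beta^I\odot\Phi_I^\flat$.
It is axial and traceless, and the canonical momentum is $\pi=\sqrt h\,k$.

\subsection{Spaces and operators}

The \emph{data} of a perturbation are the variations $z=(q,p)=(\delta h,\delta\pi)$ at $t=0$.
We write $\cC z=0$ for the linearized constraints.
Let $\cO$ be the formally self-adjoint Hessian, at the background, of the Hamiltonian
\begin{equation}\label{Ham}
H(h,\pi)=\int_\Sigma\Big\{\frac{N}{\sqrt h}\Big(|\pi|^2-\frac{(\tr\pi)^2}{d-1}\Big)-NR(h)\sqrt h+\pi\cdot L_\beta h\Big\}.
\end{equation}
Up to a positive factor, the canonical energy is
$$\cE(z)=\frac12\int_\Sigma z\cdot\cO z .$$

We call $z$ \emph{admissible}, and write $z\in\cA$, if it is smooth on $\oS$, vanishes for large $r$, solves $\cC z=0$, and satisfies on each component $B'$ of $B$
\begin{equation}\label{adm}
q(n,\cdot)|_{TB}=0,\qquad \tr_Bq=0,\qquad \delta H_B=0,\qquad \int_{B'}e_I\cdot n=0 .
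\end{equation}
Here $n$ is the unit normal of $B$, $H_B$ is its mean curvature, and $e_I^a=\delta(\pi^{ab}h_{bc})\Phi_I^c$.
These conditions express the horizon gauge of \cite{HW}, together with the requirement that the area and the angular momenta be unchanged to first order.
The data need not vanish on $B$.
By $\ind\cE$ we mean the supremum of the dimensions of the subspaces of $\cA$ on which $\cE$ is negative definite.

Let $\cS$ be the space of smooth real solutions of \eqref{LE} whose support meets each slab $|t|\le t_0$ in a compact subset of $M$.
It splits under $\iota$ as $\Sev\oplus\Sod$.
We will see that $\cE\ge0$ on $\Sod$.
Let $\cH$ be the Hilbert space obtained from $(\Sod,\cE)$ by dividing out the null vectors and completing.
Our basic operator is
\begin{equation}\label{defL}
\cL=\text{the closure in $\cH$ of }-\dt^2|_{\Sod}.
\end{equation}
Throughout, $\dt$ acts on tensors as a Lie derivative.
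We will show that $\cL$ is self-adjoint, and $\ngt\cL$ denotes the dimension of its negative spectral subspace.

A \emph{growing mode} is a complex solution $u$ of \eqref{LE} with $\dt u=\lb u$ and $\re\lb>0$, which is smooth on $M\cup H^+$ and, with all its derivatives, decays faster than any power of $r$.
It is \emph{trivial} if $u=L_\xi g$ for some smooth vector field $\xi$ on $M$, with no condition on $\xi$ at the horizon or at infinity.
Let $\mathfrak n$ be the sum over all $\lb$ of the dimensions of the spaces of growing modes modulo the trivial ones.

\subsection{Main results}

Our first theorem is the criterion.

\begin{theorem}\label{main}
Let $g$ be a stationary black hole as in Subsections \ref{ss-sym} and \ref{ss-bh}. Then

(i) if $\cE\ge0$ on $\cA$, every growing mode is trivial;

(ii) every nontrivial growing mode has a real exponent;

(iii) if $\cE(z)<0$ for some $z\in\cA$, there is a nontrivial growing mode.

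\noindent More precisely,
$$\mathfrak n=\ngt\cL=\ind\cE .$$
The exponents of the nontrivial modes are bounded, have finite multiplicity, and can accumulate only at $0$.
\end{theorem}

Our second theorem concerns the Myers--Perry family, with $\TT$ the torus of all its rotation planes.
Durkee and Reall \cite{DR} conjectured that an extremal black hole is unstable if its near-horizon geometry violates a Breitenlohner--Freedman bound.
Hollands and Ishibashi \cite{HI} proved this in the sense that the extremal black hole has data of negative canonical energy.
We obtain growing modes for the nearby non-extremal black holes.

\begin{theorem}\label{examples}
(i) Suppose that an extremal Myers--Perry black hole has a $j$-dimensional space of solutions of $\cC z=0$, of class $H^2\times H^1$ and compactly supported in the exterior, on which $\cE$ is negative definite.
Then $\mathfrak n\ge j$ for every non-extremal Myers--Perry black hole with sufficiently close parameters.

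(ii) Let $D\ge7$ be odd.
Every non-extremal Myers--Perry black hole sufficiently close to the extremal one with equal spins has a nontrivial, purely growing mode.
\end{theorem}

Part (ii) relies on two results quoted from \cite{DR} and \cite{HI}, which are stated in Section \ref{sec-ex} and used nowhere else.
Such modes were found numerically in low dimensions (\cite{DFMRS}, \cite{DMS}).

The theorems are linear and concern axisymmetric perturbations only.
We do not prove that $\mathfrak n$ is finite.
The energy is tested on data that vanish near infinity, whereas \cite{HW} and \cite{PW} also allow decaying data.
The reduction of the latter to the former is a gluing problem for the constraints, which we do not treat.

In Section \ref{sec-sys} we set up the system and prove that $\cL$ is self-adjoint.
In Section \ref{sec-stab} we attach an eigenvector of $\cL$ to each nontrivial growing mode, which gives $\mathfrak n\le\ngt\cL\le\ind\cE$.
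Section \ref{sec-inst} proves the reverse inequalities.
We first move the data off the horizon, then represent them in $\cH$, and finally obtain the modes as residues of $(\cP^\lb)^{-1}$.
Section \ref{sec-ex} contains the examples.
Two appendices treat the axes and an estimate at the horizon.

\section{The symmetric system}\label{sec-sys}

\subsection{The equations in Hamiltonian form}

Along a causal curve $|d\rho/dt|\le C\rho$ near $B$, and $|dr/dt|\le C$ for large $r$.
So the slices $t=\mathrm{const}$ are Cauchy surfaces of $M$.
We recall some standard facts (see \cite{Mon}, \cite{HW}).
Let $J(a,b)=(b,-a)$.
The data of a solution satisfy
$$\cC z=0,\qquad \dot z=J\big(\cO z+\cC^*(\delta N,\delta\beta)\big).$$
The data of $L_\xi g$ are $J\cC^*\xi$, where $\xi$ is split into its normal and tangential parts.
Every solution of $\cC z=0$ is the data of a solution of \eqref{LE}, unique up to gauge, which can be taken in harmonic gauge.
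If $z\in C_c^\infty(\Sigma)$, this solution can be taken in $\cS$.

For any smooth symmetric tensor $u$ with data $(q,p)$, and $\gamma\in\cS$ with data $(q',p')$, let
$$\omega(u,\gamma)=\frac12\int_\Sigma(q\cdot p'-q'\cdot p),\qquad \cE(u,\gamma)=\omega(\dt u,\gamma).$$
Both vanish if $u$ is pure gauge.
If $u$ is a solution, then $\omega$ is conserved, and
\begin{equation}\label{cons}
\cE(u,\gamma)=-\omega(u,\dt\gamma)=\frac12\int_\Sigma(q',p')\cdot\cO(q,p).
\end{equation}
In particular, adding $J\cC^*\xi$ with $\xi\in C_c^\infty(\Sigma)$ to a solution of the constraints does not change its energy.

The reflection $\iota$ reverses both $\omega$ and $\dt$.
Hence even and odd data are $\cE$-orthogonal, and $\dt$ interchanges $\Sev$ and $\Sod$.
Even data have $q$ polar and $p$ axial, and odd data have $q$ axial and $p$ polar.

We need two features of $\cO$ that can be read off from \eqref{Ham}.
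Only its $qq$ entry is of second order, and the second-order coefficients are $O(N)$.
The entries that involve $p$ are of order zero with coefficients $O(N)$, because on invariant tensors $L_\beta$ is algebraic in $d\beta^I\otimes\Phi_I=O(N)$.

Let $\chi_\ep$ be a function of $\log\rho/\log\ep$ with
\begin{equation}\label{cutoff}
\chi_\ep=0\ \text{ for }\rho\le\ep^2,\qquad \chi_\ep=1\ \text{ for }\rho\ge\ep,\qquad
|\nabla^j\chi_\ep|\le\frac{C_j}{\rho^{j}|\log\ep|}\quad(j\ge1).
\end{equation}
Then $\int N|\nabla\chi_\ep|^2\to0$.
The identity $2\chi\cO\chi=\chi^2\cO+\cO\chi^2-[\chi,[\chi,\cO]]$ therefore gives
\begin{equation}\label{ims}
\cE(\chi_\ep z)=\frac12\int\chi_\ep^2\,z\cdot\cO z+O\Big(\int N|\nabla\chi_\ep|^2\Big)\longrightarrow\cE(z)
\end{equation}
for all $z$ that are smooth on $\oS$ and vanish for large $r$.

Finally, the symbol of $\cP$ is positive on nonzero covectors that annihilate $\dt$ and all $\Phi_I$.
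So on any compact subset of $M$,
\begin{equation}\label{ell}
\cP+C\dt^2+C\sum_IL_{\Phi_I}^2\quad\text{is elliptic for large }C .
\end{equation}
The last sum vanishes on our tensors.

\subsection{The horizon}

Near $H^+$ we use the coordinates $v=\kappa^{-1}\log V$, $x=UV$ and $\theta$.
Then $\D_v=K$, which acts on our tensors as $\dt$ does.
Since $dx$ is a multiple of $K^\flat$ on $H^+$, we have for small $x\ge0$
\begin{equation}\label{ginv}
g^{xx}=xa,\qquad g^{xA}=xa^A,\qquad a>0,\qquad g^{vx}>0,\qquad (g^{AB})>0,
\end{equation}
where $A,B$ refer to $\theta$ and $a,a^A$ are smooth.

For large $C$ the covector $d(v-Cx)$ is timelike near $H^+$.
Interpolating between it and $dt$ in the collar, we get a function $t_*$ with timelike gradient on $M\cup H^+$, such that $\dt t_*=1$ and $t_*=t$ outside the collars.
The flow of $\dt$ identifies $M\cup H^+$ with $\RR\times\Sigma_*$, where $\Sigma_*=\{t_*=0\}$ is a manifold with boundary.

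Let $\cY^\ell$ be the space of tensors $f$ on $\Sigma_*$ with $\langle r\rangle^\ell f\in H^\ell$, and let $\cY^\infty=\bigcap_\ell\cY^\ell$.
The horizon is null, so the forward Cauchy problem for $\cP$ needs no boundary condition there.
For the norm $\|w\|_\ell=\|\langle r\rangle^\ell w\|_{H^{\ell+1}}+\|\dt w\|_{\cY^\ell}$ on the slices of $t_*$, the usual energy estimate reads
\begin{equation}\label{energy}
\|w(\tau)\|_\ell\le C_\ell e^{\Lambda_\ell\tau}\Big(\|w(0)\|_\ell+\int_0^\tau e^{-\Lambda_\ell s}\|\cP w(s)\|_{\cY^\ell}\,ds\Big).
\end{equation}

Let $T_s$ denote translation by $s$ in time.
Fix a smooth function $\zeta(t)$ equal to $0$ for $t\le0$ and to $1$ for $t\ge1$.
If $\gamma\in\cS$ is in harmonic gauge, then $\zeta\gamma$ is the forward solution with the source $[\cP,\zeta]\gamma\in C_c^\infty(M)$.
By \eqref{energy} and gauge invariance, there is a number $\Lambda$, independent of $\gamma,\gamma'\in\cS$, such that
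\begin{equation}\label{expbd}
|\cE(T_s\gamma,\gamma')|\le C_{\gamma,\gamma'}\,e^{\Lambda|s|}.
\end{equation}

\subsection{The constraints}

For a bounded connected domain $\Omega$ with smooth boundary, let $\cZ(\Omega)=H_0^2\times H_0^1$.
We extend its elements by zero.
The next lemma is a simple linear form of the gluing method of \cite{CS} and \cite{CD}.

\begin{lemma}\label{lem-corr}
Let $(h_\ep,\pi_\ep)\to(h_0,\pi_0)$ smoothly on $\overline\Omega$, and let $\cC_\ep:\cZ(\Omega)\to L^2(\Omega)$ be the linearized constraint operators.

(i) $\cC_0$ has closed range and $\ker\cC_0^*$ is finite-dimensional.
If $\cC_0^*\xi$ is smooth in $\Omega$, so is $\xi$.

(ii) Suppose that $\dim\ker\cC_\ep^*\ge\dim\ker\cC_0^*$.
Then for small $\ep$ the orthogonal projection $\Pi_\ep$ onto $\ker\cC_\ep$ satisfies $\|z-\Pi_\ep z\|_{\cZ}\le C\|\cC_\ep z\|_{L^2}$, with $C$ independent of $\ep$.
\end{lemma}

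\begin{proof}
Let $\xi=(\nu,Y)$.
Up to nonzero factors, the two components of $\cC_\ep^*\xi\in H^{-2}\times H^{-1}$ are $\nabla^2\nu-h\Delta\nu$ and $L_Yh$.
The remaining terms are of order zero in $\nu$, and, in the first component only, of order one in $Y$.
Moreover $\nabla^2Y$ is a combination of $\nabla L_Yh$ and $Y$.
We apply twice the inequality of Ne\v cas \cite{Ne},
$$\|f\|_{H^{-j}}\le C\big(\|\nabla f\|_{H^{-j-1}}+\|f\|_{H^{-j-1}}\big),\qquad j=0,1,$$
and obtain, uniformly in $\ep$,
\begin{equation}\label{necas}
\|\xi\|_{L^2}\le C\big(\|\cC_\ep^*\xi\|_{H^{-2}\times H^{-1}}+\|\xi\|_{H^{-1}}\big).
\end{equation}
This gives the closed range and the finite-dimensional kernel.
The same expressions for $\nabla^2\nu$ and $\nabla^2Y$ give the smoothness by a bootstrap.

By duality, (ii) is equivalent to the bound $\|\xi\|\le C\|\cC_\ep^*\xi\|$ on $(\ker\cC_\ep^*)^\perp$.
If it fails along a sequence, adjoin to an orthonormal basis of $\ker\cC_\ep^*$ a further orthogonal unit vector $\xi_\ep$ with $\cC_\ep^*\xi_\ep\to0$.
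By \eqref{necas} a subsequence of these families converges in $L^2$.
The limit is an orthonormal family in $\ker\cC_0^*$ with more than $\dim\ker\cC_0^*$ elements, which is impossible.
\end{proof}

\begin{lemma}\label{lem-smooth}
Every solution $z\in H^2\times H^1$ of $\cC z=0$ with compact support in $\Sigma$ is a limit in $H^2\times H^1$ of data of elements of $\cS$, supported in a fixed compact set.
\end{lemma}

\begin{proof}
Solve the Cauchy problem in harmonic gauge.
The solution is continuous in time with values in $H^2\times H^1$, and its support is spatially compact.
Mollify it in $t$.
All time derivatives of the mollified solution are locally in $H^2$, so it is smooth by \eqref{ell}.
\end{proof}

\begin{lemma}\label{lem-nondeg}
A smooth solution $u$ of \eqref{LE} with $\omega(u,\gamma)=0$ for all $\gamma\in\cS$ is pure gauge.
\end{lemma}

\begin{proof}
Let $z$ be the data of $u$, and exhaust $\Sigma$ by domains $\Omega_j\Subset\Sigma$.
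By Lemma \ref{lem-smooth}, $Jz$ annihilates the kernel of $\cC$ in $\cZ(\Omega_j)$.
By Lemma \ref{lem-corr}(i), the equation $z=J\cC^*\xi$ has smooth solutions on $\Omega_j$, which form a finite-dimensional affine space.
The restrictions to $\Omega_j$ of the solutions on $\Omega_l$ decrease as $l\to\infty$, so they stabilize.
Hence there is a solution $\xi$ on all of $\Sigma$.
Thus $u$ has the data of a pure gauge solution.
\end{proof}

\subsection{Growing modes}

It is convenient to allow powers of time.
For $\re\lb>0$, a tensor is \emph{of type $\lb$} if it is a finite sum $e^{\lb t_*}\sum_jt_*^jw_j$ with $w_j\in\cY^\infty$.
On such tensors $\dt$ and $\dt+\lb$ are invertible, and $\dt-\lb$ is surjective.
The growing modes are the solutions of type $\lb$ that are annihilated by $\dt-\lb$.

\begin{lemma}\label{lem-gauge}
If $u$ is of type $\lb$ and pure gauge, then $u=L_\xi g$ with $\xi$ of type $\lb$.
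\end{lemma}

\begin{proof}
Let $u=L_\xi g$.
For large $j$ the field $(\dt-\lb)^j\xi$ is Killing.
The Killing fields form a finite-dimensional space, which splits into a part where $\dt-\lb$ is nilpotent and a part where it is invertible.
Subtracting from $\xi$ an element of the second part, we may assume that a power of $\dt-\lb$ annihilates $\xi$.
So $\xi=e^{\lb t_*}\sum t_*^j\xi_j$, with $\xi_j$ smooth in the interior of $\Sigma_*$.

The second derivatives $\nabla^2\xi$ are linear combinations of $\nabla u$ and the curvature times $\xi$.
This is a linear ordinary differential equation for $(\xi,\nabla\xi)$ along any curve.
Along the $x$-lines it shows that $\xi$ is smooth up to $H^+$.
Along rays to infinity it shows that $\xi$ and all its derivatives are $O(r^\alpha)$ for some $\alpha$.
For large $r$ we have
$$2\dt\xi_0=u_{00}+2\Gamma_{00}^c\xi_c,\qquad \dt\xi_i=u_{0i}-\D_i\xi_0+2\Gamma_{0i}^c\xi_c,$$
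with $\Gamma=O(r^{-1})$.
Since $\dt$ is invertible, these equations improve $\alpha$ to $\alpha-1$, first for $\xi_0$ and then for $\xi_i$.
Repeating this gives $\xi_j\in\cY^\infty$.
\end{proof}

\subsection{Properties of $\cL$}

Let $z=(q,p)$ be odd.
By Lemma \ref{lem-axial} we can write $q=2A^I\odot\Phi_I^\flat$ with smooth polar one-forms $A^I$.
Define the polar tensor $\tilde p$ by
\begin{equation}\label{ptilde}
p=\sqrt h\,\tilde p-2\Phi_I\odot\pi(A^I,\cdot).
\end{equation}
Let $F^I=dA^I$, $G_{IJ}=h(\Phi_I,\Phi_J)$ and $|F|^2=G_{IJ}F^I_{ab}F^{Jab}$, and put
$$\cK(z)=\int_\Sigma N\Big(|\tilde p|^2+\frac14|F|^2\Big)\dvol .$$
The positivity in the next lemma is due to Prabhu and Wald \cite{PW}.
We need a version with compactly supported gauge transformations, so we give a proof.

\begin{lemma}\label{lem-kin}
Let $z$ be odd, smooth on $\oS$ and zero for large $r$. Then
\begin{equation}\label{kin}
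\cE(z)=\cK(z)-\frac1{d-1}\int_\Sigma N(\tr\tilde p)^2\dvol .
\end{equation}
If also $\cC z=0$, then
\begin{equation}\label{kininf}
\cE(z)=\inf_{\nu\in C_c^\infty(\Sigma)}\cK\big(z+J\cC^*(\nu,0)\big)\ \ge\ 0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ims} it is enough to prove \eqref{kin} for $z\in C_c^\infty(\Sigma)$.
The bundle map $S_s=1+s\Phi_I\otimes A^I$ has determinant one and fixes the $\Phi_I$ and the $d\beta^I$.
Let $h_s$ and $\pi_s$ be the pullbacks by $S_s$ of $h$ and $\pi+s\sqrt h\,\tilde p$.
This curve has tangent $z$ at $s=0$.
The norm and trace of $\pi_s$ with respect to $h_s$, and the term $\pi_s\cdot L_\beta h_s$, are the same as for the pair $(h,\pi+s\sqrt h\,\tilde p)$.
The Kaluza--Klein formula gives $R(h_s)=R(h)-\frac14s^2|F|^2$.
The background is a critical point of $H$, so $\cE(z)$ is the coefficient of $s^2$ in $H(h_s,\pi_s)$.
This is \eqref{kin}.

We have $\tr\tilde p=(1-d)\tau$, where $\tau=\delta(\tr k)$.
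Adding the odd data $J\cC^*(\nu,0)$ preserves $\cE$ and changes $\tau$ to $\tau+(\Delta-|k|^2)\nu$.
So it suffices to make this function arbitrarily small in $L^2(N\dvol)$.
By Hardy's inequality and elliptic theory, the problem
$$(\Delta-|k|^2)\nu_0=-\tau,\qquad \nu_0|_B=0,$$
has a solution that is smooth on $\oS$, with $\nabla\nu_0$ and $\nu_0/\langle r\rangle$ in $L^2$.
Cutting off $\nu_0$ at $r\sim R$ makes an error that is $O(1/R)$ in $L^2$.
Since $\nu_0=O(\rho)$, multiplying by $\chi_\ep$ makes an error that is $O(1)$ for $\rho\le\ep^2$, and $O(1+(\rho|\log\ep|)^{-1})$ for $\ep^2\le\rho\le\ep$.
Its norm in $L^2(N\dvol)$ tends to zero.
\end{proof}

Thus $\cH$ is well defined.
We denote its inner product by $\langle\cdot,\cdot\rangle$, and extend it bilinearly to complex vectors.
By \eqref{cons}, $-\dt^2$ is symmetric on $\Sod$, so it preserves the null vectors, and
\begin{equation}\label{Lform}
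\langle\cL\gamma,\gamma\rangle=\cE(\dt\gamma,\dt\gamma),\qquad\gamma\in\Sod .
\end{equation}

\begin{lemma}\label{lem-L}
The operator $\cL$ is self-adjoint and $\cL\ge-\Lambda^2$.
For $\gamma,\gamma'\in\Sod$ and $\re\lb>\Lambda$,
\begin{equation}\label{lap}
\int_0^\infty e^{-\lb s}\,\cE(T_s\gamma,\gamma')\,ds=\lb\big\langle(\lb^2+\cL)^{-1}\gamma,\gamma'\big\rangle .
\end{equation}
\end{lemma}

\begin{proof}
We use an argument of Chernoff \cite{Ch}.
The odd part of $T_s\gamma$ is $\gamma(s)=\frac12(T_s+T_{-s})\gamma$.
It is a smooth curve in $\cH$ with $\gamma''=-\cL\gamma$ and $\gamma'(0)=0$.
By \eqref{expbd},
$$\|\gamma(s)\|^2=\tfrac12\cE(T_{2s}\gamma,\gamma)+\tfrac12\cE(\gamma,\gamma)\le Ce^{2\Lambda|s|}.$$
Suppose that $\cL^*w=\mu w$ with $\mu=\pm iR$ and $R>2\Lambda^2$.
Then $\langle w,\gamma(s)\rangle=\langle w,\gamma\rangle\cos(s\sqrt\mu)$, which grows too fast unless $\langle w,\gamma\rangle=0$.
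Hence $w=0$, and $\cL$ is self-adjoint.

It follows that $\gamma(s)=\cos(s\sqrt{\cL})\gamma$, and the bound on $\|\gamma(s)\|$ gives $\cL\ge-\Lambda^2$.
Since $\cE(T_s\gamma,\gamma')=\langle\gamma(s),\gamma'\rangle$, the spectral theorem gives \eqref{lap}.
\end{proof}

\section{Linear stability}\label{sec-stab}

\subsection{Growing modes have finite kinetic energy}

The data of a growing mode are in general singular at $B$.
We first remove enough of the singularity by a change of gauge.

\begin{lemma}\label{lem-flat}
For every solution $u$ of type $\lb$ there is a unique $u^\flat$ in the complexification of $\cH$ such that
$\langle u^\flat,\gamma\rangle=\cE(u,\gamma)$ for all $\gamma\in\Sod$.
\end{lemma}

\begin{proof}
For $Y$ tangent to $H^+$ we have $\nabla_YK=w(Y)K$, with a one-form $w$ such that $w(K)=\kappa$.
Therefore, on $H^+$,
$$(L_\xi g)_{vv}=2(\D_v-\kappa)\xi_v,\qquad (L_\xi g)_{vA}=\D_v\xi_A+\D_A\xi_v-2w_A\xi_v .$$
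We set these equal to $u_{vv}$ and $u_{vA}$, and solve for $\xi_v$ and then $\xi_A$ in the form $e^{\lb v}$ times a polynomial in $v$.
We extend $\xi$ to a field of type $\lb$ and subtract $L_\xi g$ from $u$.
This does not change $\cE(u,\cdot)$.
So we may assume that $u_{vv}$ and $u_{vA}$ vanish at $x=0$.

On $\Sigma$ we have $U=V=\rho$, $x=\rho^2$ and $|e^{\lb v}|=\rho^{\re\lb/\kappa}$.
Fix $0<\alpha<\re\lb/\kappa$.
Since $dv=dV/(\kappa V)$ and $dx=U\,dV+V\,dU$, the components of $u$ in the coordinates $(U,V,\theta)$ are $O(\rho^\alpha)$ on $\Sigma$.
Each derivative costs at most one power of $\rho$.
Hence the odd part $z=(q,p)$ of the data of $u$ satisfies
$$\nabla^jq=O(\rho^{\alpha-j}),\qquad p=O(\rho^{\alpha-1}),$$
and it decays rapidly at infinity.

We treat the real and imaginary parts separately.
Let $\chi$ be the product of $\chi_\ep$ and a cutoff at $r\sim1/\ep$.
By the structure of $\cO$, the integrand of $\cE(\chi z)$ is $O(\rho^{2\alpha-1})$ near $B$, uniformly in $\ep$.
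So is $N|\tilde p|^2$, because $|\tilde p|\le C(|p|+|q|)$.
By \eqref{kin}, $\cK(\chi z)$ is bounded, and Fatou's lemma gives $\cK(z)<\infty$.

Now let $\gamma\in\Sod$ have data $z'$.
By \eqref{cons} and the polarized form of \eqref{kin},
$$|\cE(u,\gamma)|\le C\,\cK(z)^{1/2}\cK(z')^{1/2}.$$
The left side is unchanged by compactly supported gauge transformations of $z'$.
By \eqref{kininf} it is at most $C\|\gamma\|$.
The Riesz representation theorem completes the proof.
\end{proof}

\subsection{Growing modes are pure}

\begin{lemma}\label{lem-pure}
Let $u$ be a solution of type $\lb$.

(i) $\cL u^\flat=-\lb^2u^\flat$.

(ii) $u$ differs from a growing mode with exponent $\lb$ by a pure gauge solution.

(iii) If $u$ is a growing mode, then $u^\flat=0$ if and only if $u$ is trivial.
\end{lemma}

\begin{proof}
For $\gamma\in\Sod$ we have $\langle u^\flat,\cL\gamma\rangle=-\cE(\dt^2u,\gamma)$.
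As $\cL$ is self-adjoint, this means that $\cL u^\flat=-(\dt^2u)^\flat$.
Hence a power of $\cL+\lb^2$ annihilates $u^\flat$.
A self-adjoint operator has no Jordan chains, so (i) follows.

Next we claim that a solution $w$ of type $\lb$ is pure gauge if $(\dt^jw)^\flat=0$ for all $j\ge0$.
Let $W$ be the span of the $\dt^jw$.
It is finite-dimensional and $\dt W=W$.
The hypothesis says that $\omega(\dt W,\Sod)=0$, so $\omega(W,\Sod)=0$.
For $\gamma\in\Sev$ and $w'\in W$, we get $\omega(\dt w',\gamma)=-\omega(w',\dt\gamma)=0$, because $\dt\gamma$ is odd.
Thus $\omega(W,\cS)=0$, and Lemma \ref{lem-nondeg} proves the claim.
This gives (iii), the converse direction being clear.

Finally, let $w=(\dt-\lb)u=(\dt^2-\lb^2)u'$, where $u'=(\dt+\lb)^{-1}u$ is again a solution of type $\lb$.
By (i) applied to $\dt^ju'$, we have $(\dt^jw)^\flat=0$ for all $j$.
By the claim and Lemma \ref{lem-gauge}, $w=L_\xi g$ with $\xi$ of type $\lb$.
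Choose $\eta$ of type $\lb$ with $(\dt-\lb)\eta=\xi$.
Then $u-L_\eta g$ is a growing mode.
\end{proof}

\subsection{Proof of stability}

By Lemma \ref{lem-pure}, the map $u\mapsto u^\flat$ embeds the growing modes with exponent $\lb$, modulo the trivial ones, into $\ker(\cL+\lb^2)$.
If there is a nontrivial mode, then $\lb^2$ is real.
Since $\re\lb>0$, we get $\lb>0$.
This proves Theorem \ref{main}(ii), and it also shows that $\mathfrak n\le\ngt\cL$.

The space $\Sod$ is a core for $\cL$.
So for every integer $j\le\ngt\cL$ there is a $j$-dimensional subspace of $\Sod$ on which $\langle\cL\gamma,\gamma\rangle$ is negative definite.
By \eqref{Lform}, the data of the solutions $\dt\gamma$ then form a $j$-dimensional subspace of $\cA$ on which $\cE$ is negative definite.
Therefore
\begin{equation}\label{upper}
\mathfrak n\le\ngt\cL\le\ind\cE,
\end{equation}
which proves Theorem \ref{main}(i).

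\section{Linear instability}\label{sec-inst}

We now prove the reverse inequalities.
The first two subsections remove the restriction to time derivatives, and the last two produce the modes.

\subsection{Moving the data off the horizon}

\begin{lemma}\label{lem-dense}
For every integer $j\le\ind\cE$ there is a $j$-dimensional subspace of $\Sev$ on which $\cE$ is negative definite.
\end{lemma}

\begin{proof}
The even part of admissible data is admissible.
The odd part has nonnegative energy by Lemma \ref{lem-kin}.
So there is a $j$-dimensional space $W$ of even admissible data on which $\cE$ is negative definite.
Let $z=(q,p)\in W$.
We will construct compactly supported solutions $z_\ep$ of the constraints, linear in $z$, with $\cE(z_\ep)\to\cE(z)$.

In this proof $s$ denotes the distance to $B$, which is comparable to $\rho$, and $n=\D_s$.
We take $\chi=\chi_\ep$ as in \eqref{cutoff} with $s$ in place of $\rho$.
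Then $s\chi'$ and $s^2\chi''$ are $O(1/|\log\ep|)$.

\emph{The Hamiltonian constraint.}
Its only terms with derivatives are $\dv\dv q-\Delta\tr q$.
The level sets of $s$ have second fundamental form $O(s)$.
Writing $\tr_s$ and $\dv_s$ for the trace and divergence along them, we find that the commutator of these terms with $\chi$ is
$$-\chi''\tr_sq+2\chi'\big(\dv_s(q(n,\cdot))-\D_s\tr_sq\big)+O(s\chi').$$
The first three conditions in \eqref{adm} say that $\tr_sq=O(s^2)$ and that the tangential part of $q(n,\cdot)$ is $O(s)$.
So the commutator is $O(1/|\log\ep|)$.

\emph{The momentum constraint.}
We write it as $\nabla_b\pi^b{}_a=0$.
Since $\pi\cdot q=0$, its error for $\chi z$ is $\chi'\sqrt h\,\mathbf j$, where $\sqrt h\,\mathbf j_a=n_b\,\delta(\pi^b{}_a)$.
The one-form $\mathbf j$ is axial, hence tangent to the orbits.
An axial Killing field of $B$ has the form $f^I\Phi_I$ with $df^I\odot\Phi_I^\flat=0$, so the $f^I$ are locally constant.
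By the last condition in \eqref{adm}, $\mathbf j|_B$ is orthogonal to all such fields.
Hence the elliptic equation $\dv_B(L_Yh_B)=\mathbf j|_B$ has an axial solution $Y$, where $h_B$ is the metric of $B$.
Let $\tau=L_Yh_B$, extended to the collar as an axial tensor tangent to the level sets of $s$, and put
$$z_\ep^0=\chi z-(0,\chi'\sqrt h\,\tau).$$
The error in the momentum constraint is now $O(s\chi')$.
The new term adds a multiple of $\chi'\,k\cdot\tau$ to the Hamiltonian constraint.
This is also $O(s\chi')$, because the part of $k$ tangent to $B$ vanishes on $B$.
Altogether
$$\|\cC z^0_\ep\|_{L^2}\to0 .$$
The entries of $\cO$ that involve $p$ are $O(N)$, so the term with $\tau$ changes the energy by $O(\int N(|\chi'|+|\chi'|^2))\to0$.
By \eqref{ims}, $\cE(z_\ep^0)\to\cE(z)$.

\emph{The correction.}
Let $\Omega_0$ be $\Sigma$ with the region $r\ge R$ removed, where $R$ is so large that $W$ vanishes for $r\ge R-1$.
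Let $\Omega_\ep=\Omega_0\cap\{s>\ep^2/2\}$.
We identify $\Omega_\ep$ with $\Omega_0$ by equivariant diffeomorphisms that converge smoothly to the identity.
An element of $\ker\cC^*$ is determined by a finite jet at one point, so restriction from $\Omega_0$ to $\Omega_\ep$ is injective on this kernel.
Thus Lemma \ref{lem-corr}(ii) applies.
It gives $c_\ep\in\cZ(\Omega_\ep)$ such that $z_\ep=z_\ep^0+c_\ep$ solves the constraints and $c_\ep\to0$ in $H^2\times H^1$.
The first component of $z_\ep^0$, and $N$ times the second, are uniformly bounded.
Hence
$$\cE(z_\ep)-\cE(z_\ep^0)=\int z_\ep^0\cdot\cO c_\ep+\cE(c_\ep)\to0 .$$

For small $\ep$ the form $z\mapsto\cE(z_\ep)$ is therefore negative definite on $W$.
We apply Lemma \ref{lem-smooth} to the image of a basis of $W$, and take even parts, which does not increase the energy.
\end{proof}

\subsection{Representation of the even solutions}

An even solution need not be the time derivative of an element of $\Sod$.
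The next lemma shows that it is represented by a vector in the domain of $\cL$, which is all we need.

\begin{lemma}\label{lem-sharp}
There is a linear map $\gamma\mapsto\gamma^\sharp$ from $\Sev$ to the domain of $\cL$ such that
$\cE(\gamma,\gamma)=\langle\cL\gamma^\sharp,\gamma^\sharp\rangle$.
\end{lemma}

\begin{proof}
Let $\gamma\in\Sev$ have data $(q,p)$.
Let $\gamma'\in\Sod$ have data $z'$, described by $A^I$ and $\tilde p$ as in \eqref{ptilde}.
Then
$$\omega(\gamma,\gamma')=\frac12\int_\Sigma q\cdot\tilde p\dvol-\int_\Sigma e_I(A^I),$$
where $e_I=\delta(\pi\Phi_I^\flat)$ is formed from $(q,p)$ as in \eqref{adm}.
These vector densities have compact support.
They are divergence free by the momentum constraint, because $\Phi_I$ preserves both $h$ and $q$.
For polar one-forms $\alpha^I$ we have
$$e_I(\alpha^I)=p(\alpha^I,\Phi_I^\flat)+q\big(\Phi_I,\pi(\alpha^I,\cdot)\big),$$
so $e_I$ satisfies the pointwise bound required in Lemma \ref{lem-poinc}.
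That lemma gives $|\omega(\gamma,\gamma')|\le C_\gamma\cK(z')^{1/2}$.
By gauge invariance and \eqref{kininf}, $|\omega(\gamma,\gamma')|\le C_\gamma\|\gamma'\|$.
Define $\gamma^\sharp\in\cH$ by $\langle\gamma^\sharp,\gamma'\rangle=\omega(\gamma,\gamma')$.

By \eqref{cons},
$$\langle\gamma^\sharp,\cL\gamma'\rangle=-\omega(\gamma,\dt^2\gamma')=-\omega(\dt^2\gamma,\gamma')=-\langle\dt\gamma,\gamma'\rangle .$$
Since $\cL$ is self-adjoint with core $\Sod$, the vector $\gamma^\sharp$ lies in its domain and $\cL\gamma^\sharp=-\dt\gamma$.
Therefore $\langle\cL\gamma^\sharp,\gamma^\sharp\rangle=-\omega(\gamma,\dt\gamma)=\cE(\gamma,\gamma)$.
\end{proof}

Lemmas \ref{lem-dense} and \ref{lem-sharp} together give
\begin{equation}\label{lower1}
\ind\cE\le\ngt\cL .
\end{equation}

\subsection{Operators}

For tensors $u$ that are independent of $t_*$, define
$$\cP^\lb u=e^{-\lb t_*}\cP(e^{\lb t_*}u).$$
This is a differential operator on $\Sigma_*$, quadratic in $\lb$, and $\cP^\lb-\cP^0$ has order one.
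Let $\cX^\ell$ be the completion of $\cY^\infty$ in the norm
$\|\langle r\rangle^\ell u\|_{H^{\ell+1}}+\|\cP^0u\|_{\cY^\ell}$.

\begin{lemma}\label{lem-fred}
There is $\ell_0\ge2$ with the following property.
For $\ell\ge\ell_0$ the operators $\cP^\lb:\cX^\ell\to\cY^\ell$ have an inverse that is meromorphic in $\re\lb>0$, and its polar coefficients have finite rank.
\end{lemma}

\begin{proof}
Fix $\lb$ with $\re\lb>0$.
We claim that for some $R$,
\begin{equation}\label{semi}
\|u\|_{\cX^\ell}\le C\big(\|\cP^\lb u\|_{\cY^\ell}+\|u\|_{H^\ell(\Sigma_*\setminus\{r>R\})}\big).
\end{equation}
For $u$ supported near the horizon this is Lemma \ref{lem-hor}.
For $u$ supported in $r>R/2$ with $R$ large, the operator $\langle r\rangle^\ell\cP^\lb\langle r\rangle^{-\ell}$ is a small perturbation of $\Delta-\lb^2:H^{\ell+2}(\RR^d)\to H^\ell(\RR^d)$, which is invertible.
On compact subsets of the interior, \eqref{ell} gives the elliptic estimate with a gain of two derivatives.
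This also controls the commutators with a partition of unity, and \eqref{semi} follows.
The last norm in \eqref{semi} is compact relative to $\cX^\ell$.
So $\cP^\lb$ has closed range and a finite-dimensional kernel.

Now let $\lb$ be real and larger than $\Lambda_\ell$ and $\Lambda_{\ell+1}$.
Apply \eqref{energy} to $e^{\lb t_*}u$, divide by $e^{\lb\tau}$, and let $\tau\to\infty$.
This gives $\|u\|_{\cX^\ell}\le C\|\cP^\lb u\|_{\cY^\ell}$.
Given $f\in\cY^\infty$, take the forward solution of $\cP w=\phi(t_*)f$, where $\phi\in C_c^\infty(\RR)$ and $\int e^{-\lb t_*}\phi\,dt_*=1$.
By \eqref{energy} with $\ell+1$, its Laplace transform $u$ lies in $\cX^\ell$, and $\cP^\lb u=f$.
Thus $\cP^\lb$ is invertible for large real $\lb$.

The index of a continuous family of semi-Fredholm operators is constant.
Continuing from large $\lb$, we see that $\cP^\lb$ is Fredholm of index zero in the whole half-plane.
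The analytic Fredholm theorem completes the proof.
\end{proof}

\subsection{Existence of the growing modes}

\begin{lemma}\label{lem-modes}
The negative spectrum of $\cL$ consists of isolated eigenvalues $-\lb_0^2$ of finite multiplicity.
Every eigenvector is of the form $u^\flat$ for a growing mode $u$ with exponent $\lb_0>0$.
\end{lemma}

\begin{proof}
Take an element of $\Sod$, and let $\gamma$ be a gauge equivalent element of $\cS$ in harmonic gauge.
We identify the two in $\cH$.
The function
$$f(\lb)=\int_\RR e^{-\lb t_*}[\cP,\zeta]\gamma\,dt_*$$
is entire with values in $\cY^\infty$.
Put
$$w(\lb)=e^{\lb t_*}(\cP^\lb)^{-1}f(\lb).$$
By \eqref{energy}, for large $\re\lb$,
\begin{equation}\label{wrep}
w(\lb)=\int_\RR e^{-\lb s}\,T_s(\zeta\gamma)\,ds .
\end{equation}
In particular $w(\lb)$ does not depend on $\ell$.
So the Laurent coefficients of $(\cP^\lb)^{-1}f(\lb)$ lie in every $\cX^\ell$, hence in $\cY^\infty$.

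We draw two conclusions from \eqref{wrep}, which extend to $\re\lb>0$ by meromorphic continuation.
First, the left side of \eqref{LE}, evaluated on $\zeta\gamma$, has compact support.
Evaluated on $w(\lb)$ it is therefore entire in $\lb$.
Consequently the residue $w_0$ of $w(\lb)$ at any point $\lb_0$ is a solution of \eqref{LE} of type $\lb_0$.

Second, near $t=0$ the tensor $T_s(\zeta\gamma)$ vanishes if $s<0$ and equals $T_s\gamma$ if $s>1$.
By \eqref{lap}, for all $\gamma'\in\Sod$,
\begin{equation}\label{key}
\cE(w(\lb),\gamma')=\lb\big\langle(\lb^2+\cL)^{-1}\gamma,\gamma'\big\rangle+\text{an entire function of }\lb .
\end{equation}
This holds for all non-real $\lb$ with $\re\lb>0$, away from the poles.

The poles of $(\cP^\lb)^{-1}$ on $\cY^{\ell_0}$ form a discrete subset of the half-plane that does not depend on $\gamma$.
By \eqref{key}, the matrix elements of the resolvent of $\cL$ extend holomorphically across the rest of the positive $\lb$-axis.
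By Stone's formula, the negative spectrum of $\cL$ consists of points $-\lb_0^2$, where $\lb_0>0$ is a pole.
These points are isolated, so they are eigenvalues.

Let $\Pi$ be the projection onto $\ker(\cL+\lb_0^2)$.
Taking residues in \eqref{key} at $\lb_0$, we get
$$w_0^\flat=\tfrac12\Pi\gamma .$$
As $\gamma$ varies, $w_0$ stays in a finite-dimensional space, because the polar coefficients have finite rank.
The vectors $\Pi\gamma$ are dense in the eigenspace, so the eigenspace is finite-dimensional and consists of these vectors.
By Lemma \ref{lem-pure}(ii), $2w_0$ is gauge equivalent to a growing mode $u$, and $u^\flat=\Pi\gamma$.
\end{proof}

Lemma \ref{lem-modes} gives $\ngt\cL\le\mathfrak n$.
With \eqref{upper} and \eqref{lower1} this proves $\mathfrak n=\ngt\cL=\ind\cE$, and in particular Theorem \ref{main}(iii).
The last assertion of the theorem follows from Lemmas \ref{lem-L}, \ref{lem-pure} and \ref{lem-modes}. \qed

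\section{Examples}\label{sec-ex}

The Myers--Perry metrics \cite{MP} depend on a mass parameter and on $m=\lfloor(D-1)/2\rfloor$ spin parameters.
In Boyer--Lindquist coordinates they have the form \eqref{metric}.
The slices are products of an interval with $S^{D-2}$, the torus $\TT$ rotates $m$ orthogonal planes, and $\varrho$ reverses the $m$ angles.
The metrics depend smoothly on the parameters on compact subsets of the exterior, also at extremality.
The operators $\cC$ and $\cO$ are local, so they make sense for an extremal metric.

\subsection{Persistence of negative energy}

\begin{proof}[Proof of Theorem \ref{examples}(i)]
Let $W$ be the given space of data on the extremal metric $g_0$.
Choose a shell $\Omega$, bounded by two Boyer--Lindquist spheres in the exterior of $g_0$, that contains their supports.
Let $g_\ep\to g_0$ be any sequence of non-extremal members of the family.
For small $\ep$ the shell lies in the exterior of $g_\ep$.

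The kernel of $\cC_\ep^*$ corresponds to the Killing fields near $\Omega$ that commute with $\TT$ \cite{Mon}.
It contains $\dt$ and the $\Phi_I$, so its dimension is at least $m+1$.
For $g_0$ the dimension is exactly $m+1$.
Indeed, such a Killing field extends to the whole exterior, which is analytic and simply connected.
The isometry algebra consists of the time translations and a subalgebra of $\mathfrak{so}(D-1)$, and $\TT$ is a maximal torus of $SO(D-1)$.

Thus Lemma \ref{lem-corr}(ii) applies.
For $z\in W$ we have $\cC_\ep z\to0$ in $L^2$, so $\Pi_\ep z\to z$ in $\cZ(\Omega)$.
The energy of $\Pi_\ep z$ with respect to $g_\ep$ therefore converges to the energy of $z$ with respect to $g_0$.
For small $\ep$ it is negative definite on $W$.
By Lemma \ref{lem-smooth}, $\ind\cE\ge j$ for $g_\ep$, and Theorem \ref{main} gives $\mathfrak n\ge j$.
\end{proof}

\subsection{Equal spins near extremality}

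Durkee and Reall \cite{DR} associate with an extremal black hole an elliptic operator on a cross-section of its horizon.
Its eigenvalues are the effective squared masses of the gravitational perturbations of the near-horizon geometry.
We normalize it as in \cite{HI}, so that the Breitenlohner--Freedman bound is $-1/4$.
We quote two results.

\smallskip
\noindent(a) \cite{DR}. For the extremal Myers--Perry black hole with equal spins in odd dimension $D\ge7$, this operator has an eigenvalue below $-1/4$.
Its eigenfunctions are built from the scalar harmonics of a fixed degree on $\mathbb{CP}^{(D-3)/2}$.

\smallskip
\noindent(b) \cite{HI}. If, for an extremal Myers--Perry black hole, this operator has a $\TT$-invariant eigenfunction with eigenvalue below $-1/4$, then there is a $\TT$-invariant solution of \eqref{LE} with compactly supported data and negative canonical energy.

\begin{proof}[Proof of Theorem \ref{examples}(ii)]
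The harmonics of each degree on $\mathbb{CP}^{(D-3)/2}$ include a zonal one, which is $\TT$-invariant.
So (a) provides the hypothesis of (b).
The solution in (b) has compactly supported data on the Boyer--Lindquist slice, and its energy does not depend on the Cauchy surface.
Part (i) applies with $j=1$.
The resulting mode has a real exponent by Theorem \ref{main}(ii).
\end{proof}

\appendix

\section{The axes}

In a standard chart, let $\sigma_ie^{i\varphi^i}$ ($i\le j$) be the complex coordinates, $\varphi^i$ ($i>j$) the remaining angles, and $\eta$ the coordinates in $\RR^l$.
Then $(\sigma,\eta)$ are coordinates on $Q$, which is a manifold with corners.
We denote its interior by $Q_0$.
Locally, the matrix $G$ is comparable to $\mathrm{diag}(\sigma_1^2,\dots,\sigma_j^2,1,\dots,1)$, and the metric of $Q$ is comparable to the Euclidean one.
The volume of $\Sigma$ projects to a measure $\mu$ on $Q$ that is comparable to $\sigma_1\cdots\sigma_j\,d\sigma\,d\eta$.

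\begin{lemma}\label{lem-axial}
Every smooth axial symmetric two-tensor is $2A^I\odot\Phi_I^\flat$ for unique smooth polar one-forms $A^I$.
\end{lemma}

\begin{proof}
Where the action is free, this is linear algebra.
Near a point with $\sigma=0$, put $\vartheta^i=\sigma_i^2d\varphi^i$ for $i\le j$ and $\vartheta^i=d\varphi^i$ for $i>j$.
Smooth invariant tensors are combinations of polynomial invariant tensors, with coefficients smooth in $(\sigma^2,\eta)$ \cite{Po}.
The axial symmetric ones are generated by $\vartheta^I\odot d(\sigma_i^2)$ and $\vartheta^I\odot d\eta$.
For the same reason $\Phi_I^\flat=M_{IJ}\vartheta^J$ with a smooth matrix $M$.
At $\sigma=0$ this matrix is block triangular with positive definite diagonal blocks.
So the $\vartheta^I$ are smooth combinations of the $\Phi_I^\flat$.
\end{proof}

\begin{lemma}\label{lem-poinc}
Let $e_I$ be smooth, compactly supported, divergence-free vector densities on $\Sigma$.
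Suppose that pointwise
$$|e_I(\alpha^I)|\le C\sqrt h\,\big(G_{IJ}\,\alpha^I\cdot\alpha^J\big)^{1/2}$$
for all polar one-forms $\alpha^I$.
Then there are a compact set $\Omega\subset\Sigma$ and a constant $C'$ such that
$$\Big|\int_\Sigma e_I(A^I)\Big|\le C'\Big(\int_\Omega|F|^2\dvol\Big)^{1/2}$$
for all smooth polar one-forms $A^I$, where $F^I=dA^I$.
\end{lemma}

\begin{proof}
We regard the $A^I$ as forms on $Q$.
Choose a compactly supported vector field $Y$ on $Q$ that is smooth in $(\sigma,\eta)$.
We require that it point weakly inward at all faces, and strictly inward on the support of the $e_I$.
Let $\psi_\tau$ be its flow for $0\le\tau\le\tau_0$, with $\tau_0$ small.
Since $Y\sigma_i\ge-C\sigma_i$, we have $\sigma_i\circ\psi_\tau\ge c\sigma_i$.
Hence $G\le C\,G\circ\psi_\tau$ and $\mu\le C\psi_\tau^*\mu$.
Moreover $\psi_{\tau_0}$ maps the support of the $e_I$ into a smooth domain $Q_1\Subset Q_0$.

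Cartan's formula gives
$$A^I=\psi_{\tau_0}^*A^I-df^I-\int_0^{\tau_0}\psi_\tau^*(i_YF^I)\,d\tau,$$
where the $f^I$ are locally Lipschitz on $\Sigma$.
The term $df^I$ contributes nothing, since $e_I$ is divergence free.
The last term satisfies the required bound, by the hypothesis on $e_I$, the Cauchy--Schwarz inequality and the bounds on $G$ and $\mu$.

Since $Q_0$ is simply connected, there is a smooth domain $Q_2\Subset Q_0$ containing $Q_1$ in which every loop of $Q_1$ is contractible.
By Hodge theory on $Q_2$, each $A^I$ is the sum of a smooth closed form and a form whose $L^2$ norm is at most $C\|F^I\|_{L^2(Q_2)}$.
The closed form is exact on $Q_1$, so its pullback contributes nothing.
On $Q_2$ the matrix $G$ is uniformly positive, so the other part satisfies the required bound.
\end{proof}

\section{The estimate at the horizon}

The following estimate is a form of the red-shift estimate of Dafermos and Rodnianski \cite{DaR}.
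Its use in the Fredholm theory of modes goes back to Vasy \cite{Va} and Warnick \cite{Wa}.

\begin{lemma}\label{lem-hor}
There is $\ell_0\ge2$ such that, for each $\ell\ge\ell_0$ and $\re\lb>0$, there are $\delta,C>0$ with
$$\|u\|_{H^{\ell+1}}\le C\big(\|\cP^\lb u\|_{H^\ell}+\|u\|_{H^\ell}\big)$$
for all smooth $u$ supported in $0\le x<\delta$.
\end{lemma}

\begin{proof}
We may replace $t_*$ by $v$, which conjugates $\cP^\lb$ by a smooth nonvanishing function.
We use a fiber metric and a connection pulled back from $B$, and write $\D_A$ or $\D_\theta$ for the tangential derivatives.
By \eqref{ginv} the operator is
$$P=xa\,\D_x^2+2xa^A\D_x\D_A+g^{AB}\D_A\D_B+(2\lb g^{vx}+b)\D_x+c^A\D_A+c_0,$$
where $b,c^A,c_0$ are smooth matrices and $b$ does not depend on $\lb$.
Put
$$\mathsf n=\|u\|_{H^{\ell+1}},\qquad \mathsf r=\|Pu\|_{H^\ell}+\|u\|_{H^\ell}.$$
Below, $\|\cdot\|$ is the $L^2$ norm, and $C$ may depend on $\ell$ and $\lb$ but not on small $\delta$.

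Solve the equation for $g^{AB}\D_A\D_Bu$ and differentiate it $\ell-1$ times.
By ellipticity on $B$, every derivative of $u$ of order $\ell+1$ that contains at least two tangential derivatives has norm at most $C(\delta\mathsf n+\mathsf r)$.
It remains to estimate $\D_\theta w$ and $\D_xw$, where $w=\D_x^\ell u$.
We have
$$xa\,\D_x^2w+2xa^A\D_x\D_Aw+g^{AB}\D_A\D_Bw+\big(\ell\,\D_x(xa)+2\lb g^{vx}+b\big)\D_xw=f,$$
where, by the bound just proved, $\|f\|\le C(\|\D_\theta w\|+\delta\mathsf n+\mathsf r)$.

First multiply by $\bar w$ and integrate by parts.
There are no boundary terms, and for small $\delta$ the principal quadratic form dominates $|\D_\theta w|^2$.
Therefore
$$\|\D_\theta w\|^2\le C(\mathsf n+\mathsf r)\,\mathsf r .$$

Next multiply by $\D_x\bar w$, integrate by parts, and take the real part.
This gives
\begin{multline*}
\re\int\Big((\ell-\tfrac12)\D_x(xa)+2\lb g^{vx}+b+O(x)\Big)\D_xw\cdot\D_x\bar w
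+\frac12\int_{x=0}g^{AB}\D_Aw\cdot\D_B\bar w\\
\le C\mathsf n\big(\|\D_\theta w\|+\delta\mathsf n+\mathsf r\big).
\end{multline*}
The boundary term is nonnegative, and so is $\re\lb\,g^{vx}$.
Choose $\ell_0$ so that $(\ell_0-\frac12)a\ge|b|+2$ at $x=0$.
This choice does not depend on $\lb$.
For small $\delta$ the left side is then at least $\|\D_xw\|^2$.

Adding the three estimates, we obtain
$$\mathsf n^2\le C\big(\delta\mathsf n^2+\mathsf n^{3/2}\mathsf r^{1/2}+\mathsf n\mathsf r+\mathsf r^2\big).$$
For small $\delta$ this implies $\mathsf n\le C\mathsf r$.
\end{proof}

\end{document}
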